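\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\oG}{\mathsf{G}}
\newcommand{\oD}{\mathsf{D}}
\newcommand{\oH}{\mathsf{H}}
\newcommand{\oE}{\mathsf{E}}
\newcommand{\oY}{\mathsf{Y}}
\newcommand{\oK}{\mathsf{K}}
\newcommand{\oZ}{\mathsf{Z}}
\newcommand{\oC}{\mathsf{C}}
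\newcommand{\oi}{\mathsf{i}}
\newcommand{\ome}{\mathsf{e}}
\newcommand{\vs}{\varsigma}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Mode stability of Myers--Perry black holes]
{Mode stability of five dimensional Myers--Perry black holes in the full subextremal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

Let $(\cM,g)$ be a rotating vacuum black hole in $4+1$ dimensions from the family of Myers and Perry \cite{MP}. We ask whether the linearized Einstein equations on $(\cM,g)$ have exponentially growing modes, and we prove that apart from changes of gauge they do not, for any rotation short of extremality. The space-times are the following.

\begin{deff}[Subextremal Myers--Perry black holes]\label{MP_defn}
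Let $M>0$ and $|a|+|b|<\sqrt M$. Set $x=r^2$, $\vs=\sin^2\theta$, $y=-a^2\cos^2\theta-b^2\sin^2\theta$, and
\[
\Delta_0(x)=(x+a^2)(x+b^2),\qquad \Delta(x)=\Delta_0(x)-Mx=(x-x_+)(x-x_-),\qquad x_\pm=r_\pm^2,\quad 0\leqslant r_-<r_+ .
\]
\begin{enumerate}[i)]
\item (Metric) In Boyer--Lindquist coordinates, with $(\theta,\phi,\psi)$ the Hopf coordinates on $\S^3$:
\begin{multline}\label{metric}
g=-dt^2+\frac{M}{x-y}\big(dt-a\sin^2\theta\,d\phi-b\cos^2\theta\,d\psi\big)^2
+(x-y)\Big(\frac{dx^2}{4\Delta(x)}+d\theta^2\Big)\\
+(x+a^2)\sin^2\theta\,d\phi^2+(x+b^2)\cos^2\theta\,d\psi^2 .
\end{multline}
\item (Ingoing coordinates) The metric is analytic for $r>0$ in the coordinates given by
\[
dt_+=dt+\frac{\Delta_0}{\Delta}dr,\qquad d\phi_+=d\phi+\frac{a(x+b^2)}{\Delta}dr,\qquad d\psi_+=d\psi+\frac{b(x+a^2)}{\Delta}dr .
\]
\item (Manifold) We fix $r_0\in(r_-,r_+)$ and let $\cM=\{r\geqslant r_0\}$ in these coordinates. We add functions of $r$ to $t_+,\phi_+,\psi_+$ so that they equal $t,\phi,\psi$ for large $r$, and so that the new time function has timelike gradient. Its zero set $\Sigma$ is identified with the exterior of a ball in $\R^4$. In the resulting Cartesian frame $g$ differs from the Minkowski metric by $O(r^{-2})$.
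\end{enumerate}
\end{deff}

\begin{remark}\label{MP_rem}
\begin{enumerate}[a)]
\item The event horizon $r=r_+$, and for $ab\neq0$ also the inner horizon $r=r_-$, are Killing horizons. Their generators are $\partial_t+\Omega_\pm\cdot(\partial_\phi,\partial_\psi)$, where
\[
\Omega_\pm=\Big(\frac{a}{x_\pm+a^2},\frac{b}{x_\pm+b^2}\Big),
\]
and their surface gravities satisfy $\kappa_+>0>\kappa_-$.
\item If $(a,b)\neq0$ the Killing field $\xi=\partial_t$ is space-like in part of the exterior. The conserved energy is then indefinite and waves can be amplified by superradiance.
\item On Kerr one circumvents this with the Teukolsky equation. Here the extreme curvature components do not decouple, and this fails even for Maxwell fields; see the discussion in \cite{Mar}.
\end{enumerate}
\end{remark}

\subsection{Statement of the main theorem}

A tensor field $u$ has \emph{frequency} $\omega$ if $\mathcal L_\xi u=-i\omega u$. It has \emph{azimuthal number} $m\in\mathbb Z^2$ if $\mathcal L_{\partial_\phi}u=im_1u$ and $\mathcal L_{\partial_\psi}u=im_2u$. A \emph{growing mode} is a smooth tensor field on $\cM$ with a frequency $\Im\omega>0$ whose Cartesian components lie in $H^\infty(\Sigma)$.

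\begin{theorem}[Mode stability]\label{main_thm}
Let $(\cM,g)$ be as in Definition \ref{MP_defn}. If a growing mode $u_{\alpha\beta}$ solves the linearized Einstein equations $\frac{d}{d\epsilon}\mathrm{Ric}(g+\epsilon u)|_{\epsilon=0}=0$, then $u=\mathcal L_Xg$ for a growing mode $X$ of the same frequency. Likewise, a growing mode $A_\alpha$ which solves Maxwell's equations $d\star dA=0$ is exact.
\end{theorem}

The two rotation parameters are arbitrary in the subextremal range, and no symmetry or separated form is assumed for $u$. The theorem is a statement about $\Im\omega>0$. We do not prove boundedness or decay estimates here.

\subsection{Harmonic gauge. A preliminary reduction of the main theorem}

Let $P$ be the Lichnerowicz operator on symmetric tensors of rank $s\in\{0,1,2\}$. Thus $P=\Box=\nabla^\alpha\nabla_\alpha$ for $s\leqslant1$, and $(Pu)_{\alpha\beta}=\Box u_{\alpha\beta}+2R_{\alpha\mu\beta\nu}u^{\mu\nu}$ for $s=2$. The result we actually prove is:

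\begin{theorem}[Absence of growing modes for $P$]\label{main_thm_red}
For $s=0,1,2$ and $\Im\omega>0$, the operator $P$ is a bijection of the space of growing modes of rank $s$ and frequency $\omega$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{main_thm_red} implies Theorem \ref{main_thm}]
Solve $PX=\operatorname{div}u-\frac12d\tr u$. Then $u-\mathcal L_Xg$ is a linearized solution in harmonic gauge. It is therefore annihilated by $P$, so it vanishes. For Maxwell's equations use the Lorenz gauge in the same way.
\end{proof}

\subsection{Background and further remarks}

Linear fields on black holes are studied mainly with a view to the stability of the black holes themselves. Sterbenz and Tataru \cite{ST} showed that on spherically symmetric backgrounds the charges are the only obstruction to local energy decay for Maxwell fields. Once the background rotates, an estimate of this kind first requires one to exclude growing modes. For Kerr this is Whiting's theorem \cite{Wh}, extended to real frequencies in \cite{SR,AMPW}. It underlies the decay results \cite{DRS,BT} and the proofs of nonlinear stability in the full subextremal range \cite{Hi1,Sz}. Hintz has recently proved mode stability results for Kerr--de Sitter and Kerr--Newman \cite{Hi2,Hi3}.

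Theorem \ref{main_thm} is the five dimensional counterpart of Whiting's theorem. The case $a=b=0$ is due to Ishibashi and Kodama \cite{IK,KI}, and certain sectors with $a=b$ were examined in \cite{MS}. For rapid rotation the evidence has been numerical, and not unanimous: a bar-mode instability was reported in \cite{SY}, while none was found in \cite{DHS}. In six and more dimensions there are numerically observed instabilities \cite{DFMSE,DHS}. For the scalar wave equation in five dimensions, local energy decay for slow rotation is proved in \cite{LMTT}, mode stability in \cite{CPWZ}, and Price's law in \cite{Pe}. Martini \cite{Mar} proves decay for Maxwell fields when $a=b=0$. Separation of variables was found for Maxwell fields by Lunin \cite{Lu} (see also \cite{KFK}), and very recently for gravitational perturbations by Santos \cite{Sa} and by Zhao and Lyu \cite{ZL}. We know of no earlier proof of gravitational mode stability for rapid rotation.

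Our proof deforms $(a,b)$ to zero, following the continuity method of \cite{HW,DRS}. The task is then to show that no mode can cross the real axis. For this we do not separate variables. We use the hidden symmetry of $g$ only to continue a putative real mode analytically in $x=r^2$. An outgoing mode has non-negative flux. Continued through the upper half plane it decays as $x\to-\infty$, so there its flux is zero. On the way back the flux does not change at the curvature singularity $x=y$, and it can only decrease at the inner horizon. So all fluxes vanish, and this forces the mode to be pure gauge.

Several ingredients have precedents. Monodromy around the inner horizon is used for separated equations in \cite{CLMR}. On one-forms, the operator $\oK$ below is that of Benn, Charlton and Kress \cite{BCK}. The operator $\oH$ was suggested by the covariant form of Lunin's ansatz in \cite{KFK}. Our symmetry operators presumably overlap with those behind \cite{Sa,ZL}, but we do not use those papers. The treatment of axisymmetric stationary solutions is a version of Carter's linearized no-hair argument \cite{Ca}, in the setting of \cite{HY}. The spectral theory is taken from \cite{Va,Dy,Hi}.

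\subsection{Organization of the paper}

In Section \ref{sym_sect} we construct a second order symmetry of $P$ and show that its eigenfunctions can be continued analytically. Section \ref{red_sect} reduces Theorem \ref{main_thm_red} to a statement about real frequencies. Section \ref{flux_sect} contains the flux argument and settles $\omega\neq0$. Section \ref{zero_sect} treats $\omega=0$, where the Poincar\'e symmetries and the parameters of the black hole produce stationary solutions which have to be ruled out as limits. An Appendix contains a lemma on Fuchsian equations and the facts about null geodesics needed for the spectral theory.

\subsection{Some notation}

Our curvature convention is $[\nabla_\alpha,\nabla_\beta]X_\mu=R_{\alpha\beta\mu\nu}X^\nu$, and $\mathbf R_{\alpha\beta}=[\nabla_\alpha,\nabla_\beta]$ on any tensor bundle. A bound $O(r^{-j})$ includes all derivatives, each of which gains a factor $r^{-1}$.

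We identify a symmetric tensor with the polynomial $u=u_{\alpha\cdots\beta}v^\alpha\cdots v^\beta$ in an auxiliary vector $v$. An unadorned $\partial$ means $\partial/\partial v$. We set
\[
\oG=v\cdot\nabla,\qquad \oD=\partial\cdot\nabla,\qquad \oi=\xi\cdot\partial,\qquad \ome=\xi\cdot v,\qquad f_{\alpha\beta}=\nabla_\alpha\xi_\beta,\qquad \hat f=f_{\alpha\beta}v^\alpha\partial^\beta,
\]
and $\oE=\mathcal L_\xi=\nabla_\xi+\hat f$. Then $P=\Box+\mathsf W$ with $\mathsf W=R(v,\partial,v,\partial)$. In such expressions each $\partial$ acts on $u$ only.

A field is \emph{TT} if it is divergence free and trace free. It is \emph{pure gauge} if $u=\oG X$ with $X$ of the same frequency and azimuthal number; for $s=0$ this means $u=0$. We write $\cE$ for the wave, Maxwell, or linearized Einstein operator when $s=0,1,2$, normalized so that $\cE=P$ on TT fields. It is formally self-adjoint and annihilates pure gauge fields.

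\section{Hidden Symmetries of the Lichnerowicz Operator}\label{sym_sect}

\subsection{The principal tensor}

The two-form
\[
h=-\tfrac12\,d\big[(x+y)\,dt-a(x+a^2)\sin^2\theta\,d\phi-b(x+b^2)\cos^2\theta\,d\psi\big]
\]
is smooth on $\cM$, is $O(r)$, and satisfies (see \cite{FK})
\begin{equation}\label{cky}
\nabla_\alpha h_{\beta\mu}=g_{\alpha\beta}\xi_\mu-g_{\alpha\mu}\xi_\beta .
\end{equation}
The endomorphism $Q=h^2$ multiplies $dx$ by $x$ and $d\vs$ by $y$. Differentiating \eqref{cky} and using $\mathrm{Ric}=0$ we get, with $f_\alpha=\nabla_\alpha\xi$:
\begin{equation}\label{ricci}
\Box h=2f,\qquad \mathbf R_{\alpha\beta}h=e_\beta\wedge f_\alpha-e_\alpha\wedge f_\beta,\qquad R_{\alpha\beta\mu\nu}h^{\mu\nu}=6f_{\alpha\beta}.
\end{equation}
The tensor $(\mathbf R_{\alpha\beta}h)_{\mu\nu}$ changes sign when the two pairs of indices are exchanged. Hence $h$, acting as an infinitesimal Lorentz transformation, annihilates the curvature tensor. We define
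\[
\oH=h_{\alpha\beta}v^\alpha\partial^\beta,\qquad \oY=\oD\oH-2\oi .
\]

\begin{lemma}[Commutation relations]\label{comm_lemma}
One has $[P,\oD]=0$ for $s\leqslant2$, and $[P,\oG]=0$ and $[\oD,\oG]=P$ for $s\leqslant1$. Furthermore
\begin{gather}
[\oD,\oi]=0,\qquad [\oi,\oG]=[\oD,\ome]=\nabla_\xi-\hat f,\qquad [P,\oH]=2(\oG\oi-\ome\oD),\label{comm1}\\
\oY\oG=2\oE\quad(s=0),\qquad\quad \oY\oG=4\oE+\oG\oY+\oH P+(\oH\oG-2\ome)\oD\quad(s=1).\label{comm2}
\end{gather}
In particular, if $u$ is TT and $Pu=0$, then $P\oY u=0$.
\end{lemma}

\begin{proof}
The first three identities hold on any Ricci flat manifold, and the next two hold for any Killing field. Since $[\mathsf W,\oH]=0$, the formulas \eqref{cky} and \eqref{ricci} give
\[
[P,\oH]=2\hat f+2(v^\alpha\oi-\ome\,\partial^\alpha)\nabla_\alpha=2(\oG\oi-\ome\oD).
\]
On scalars $\oD\oH\oG=4\oE$, which is the first part of \eqref{comm2}. For a one-form $X$ we have
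\[
\oH\oG X=\oG\oH X+(v\cdot h\nabla)X-|v|^2\,\oi X+\ome X .
\]
The divergences of the four terms are
\begin{align*}
\oD\oG\oH X&=\oH PX+2\oG\oi X-2\ome\oD X+\oG\oD\oH X, &\oD(|v|^2\oi X)&=2\oG\oi X,\\
\oD(v\cdot h\nabla)X&=(5\nabla_\xi+3\hat f)X-\ome\oD X+\oH\oG\oD X, &\oD\ome X&=(\nabla_\xi-\hat f)X+\ome\oD X .
\end{align*}
Combining them and subtracting $2\oi\oG X$ gives the second part. Finally $P\oY u=2\oD\oG\oi u-2P\oi u=2\oG\oD\oi u=0$.
\end{proof}

We call $u$ a \emph{constrained solution} if $Pu=0$, $u$ is TT, and $\oY u=0$. The last condition fixes the gauge completely:

\begin{lemma}\label{gauge_lemma}
A constrained solution with $\omega\neq0$ which is pure gauge vanishes.
\end{lemma}

\begin{proof}
Let $u=\oG X$. If $s=1$ then $0=\oY u=2\oE X$. If $s=2$ the TT conditions give $\oD X=0$ and $PX=0$, so $4\oE X+\oG\oY X=0$ by \eqref{comm2}. Applying $\oY$ gives $6\oE\oY X=0$, and hence $X=0$.
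\end{proof}

\subsection{The symmetry operators}

Let $\epsilon$ be the volume form. For a two-form $\varphi$ put
\[
\oK[\varphi]=\epsilon(\varphi,v,\partial,\nabla)=\tfrac12\epsilon^{\alpha\beta\mu\nu\sigma}\varphi_{\alpha\beta}v_\mu\partial_\nu\nabla_\sigma,\qquad \oK=\oK[h].
\]

\begin{lemma}\label{K_lemma}
One has $P\oK=\oK P$ for $s\leqslant2$, and $\oK\oG=\oG\oK$ for $s\leqslant1$.
\end{lemma}

\begin{proof}
\step{1}{A curvature identity}
By \eqref{cky} the tensor $\nabla(\star h)$ is totally antisymmetric. Therefore so is
\[
[\nabla^\beta,\nabla_\mu](\star h)_{\beta\nu\sigma}=\nabla^\beta\nabla_\mu(\star h)_{\beta\nu\sigma}=-\Box(\star h)_{\mu\nu\sigma}.
\]
Contracting with $v^\mu v^\nu$ and using the first Bianchi identity, we find for all vectors $v,w$:
\begin{equation}\label{hR}
\epsilon(h,v,e^\nu,e^\sigma)\,R(e_\nu,e_\sigma,v,w)=0 .
\end{equation}
For a one-form $X$, both curvature terms in $[\oK,\oG]X$ are multiples of \eqref{hR} with $w=X$. The term in which $\oG$ falls on $h$ is $\epsilon(v\wedge\xi,v,\partial,\nabla)X=0$. Thus $\oK\oG=\oG\oK$, the case $s=0$ being trivial.

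\step{2}{First order terms}
On any tensor bundle put $P=\Box+\frac12\mathbf R_{\alpha\beta}S^{\alpha\beta}$, where $S^{\alpha\beta}$ are the Lorentz generators. On polynomials $S^{\alpha\beta}=v^\alpha\partial^\beta-v^\beta\partial^\alpha$. This operator commutes with parallel bundle maps. With $T=\nabla u$ it satisfies
\[
PT=\nabla Pu-(\nabla\mathsf W)u,\qquad
P(h\otimes T)=Ph\otimes T+h\otimes PT+2\nabla^\alpha h\otimes\nabla_\alpha T+\mathbf R_{\alpha\beta}h\otimes S^{\alpha\beta}T .
\]
Now $\oK u$ is the image of $h\otimes T$ under a parallel map. By \eqref{ricci} we have $Ph=8f$, so the first term contributes $8\oK[f]u$. By equivariance the last term contributes
\[
S^{\alpha\beta}\oK[\mathbf R_{\alpha\beta}h]u-\oK[S^{\alpha\beta}\mathbf R_{\alpha\beta}h]u
=2S^{\alpha\beta}\epsilon(e_\beta,f_\alpha,v,\partial,\nabla)u-12\oK[f]u=(4-12)\oK[f]u .
\]
These two contributions cancel.

\step{3}{Zero order terms}
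What remains of $[P,\oK]u$ is the sum of
\[
I=2\epsilon(e^\nu,\xi,v,\partial,e^\sigma)\nabla_\nu\nabla_\sigma u=\epsilon(e^\nu,\xi,v,\partial,e^\sigma)R(e_\nu,e_\sigma,v,\partial)u
\]
and
\[
II=-2\epsilon(h,v,e^\nu,e^\sigma)(\nabla_\sigma R)(e_\nu,\partial,v,\partial)u
=-\epsilon(h,v,e^\nu,e^\sigma)(\nabla_\partial R)(e_\nu,e_\sigma,v,\partial)u .
\]
Here we used $s\leqslant 2$ and the two Bianchi identities. Differentiating \eqref{hR} turns the last expression into $\epsilon(\partial,\xi,v,e^\nu,e^\sigma)R(e_\nu,e_\sigma,v,\partial)u=-I$.
\end{proof}

\begin{proposition}[A Carter operator]\label{C_prop}
Define
\begin{equation}\label{C_def}
\oC=\oY\oH\oG\quad(s=0),\qquad \oC=\oK^2-2\oE\oH+\oG\oY\oH\quad(s=1),\qquad
\oC=\tfrac14\oK^2-3\oE\oH+\tfrac34\oG\oZ\quad(s=2),
\end{equation}
where $\oZ u=\oY\oH u-2\oH\oi u-\frac23\oG(Q^{\alpha\beta}u_{\alpha\beta})$. If $u$ is a constrained solution, then $P\oC u=0$.
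\end{proposition}

\begin{proof}
Suppose a field $B$ satisfies $PB=2\oG A$ and $\oD B=cA$ for a constant $c$. Then Lemma \ref{comm_lemma} gives
\begin{equation}\label{PYB}
P\oY B=2\oD\oH\oG A+2\oG\oD\oi B-2c\,\oD\ome A .
\end{equation}
For $s=0$ take $B=\oH\oG u$, $A=\oE u$ and $c=4$. The right side is $8\oE A-8\oE A=0$.

For $s=1,2$ take $B=\oH u$, $A=\oi u$ and $c=2$. Then $P\oE\oH u=2\oG\oE A$. If $s=1$ the right side of \eqref{PYB} is $4\oE A$, and the claim follows.

Let $s=2$, so that $\oD A=0$ and $\oD\oi B=2\oi A$. By \eqref{comm1} and \eqref{comm2} the right side of \eqref{PYB} equals
\[
2\oY\oG A+8\oG\oi A=8\oE A+2\oG\oD\oH A+2P\oH A .
\]
It therefore suffices to show that $\Box(Q\cdot u)=3\oD\oH A$, since this gives $P\oZ u=8\oE A$. The condition $\oY u=0$ reads $h^{\alpha\beta}\nabla_\alpha u_{\beta\mu}=-3u_{\mu\nu}\xi^\nu$. Using it with \eqref{cky}, \eqref{ricci} and the TT conditions we compute
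\[
2\nabla^\mu Q\cdot\nabla_\mu u=12\,u(\xi,\xi),\qquad \Box Q\cdot u=4(hf)\cdot u-6\,u(\xi,\xi),\qquad R_{\alpha\mu\beta\nu}Q^{\mu\nu}u^{\alpha\beta}=5(hf)\cdot u .
\]
Hence $\Box(Q\cdot u)=6\big(u(\xi,\xi)-(hf)\cdot u\big)$. The same identities give $\oD\oH A=2\big(u(\xi,\xi)-(hf)\cdot u\big)$.
\end{proof}

\subsection{Analytic continuation}

In the coordinates $(t,x,\vs,\phi,\psi)$ the metric, its inverse, $h$ and $\epsilon$ have holomorphic coefficients on
\[
\cU=\{(x,\vs)\in\C^2:\ \Delta(x)\,\vs(1-\vs)(x-y)\neq0\}.
\]
A field with given $(\omega,m)$ is described by functions of $(x,\vs)$.

\begin{deff}[Finite type]
A TT solution of $Pu=0$ with given $(\omega,m)$ is of \emph{finite type} if it belongs to a local system $\cS$ on $\cU$ of such solutions. This means that the germs in $\cS$ at each point form a finite dimensional space, and that they continue holomorphically within $\cS$ along every path in $\cU$.
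\end{deff}

\begin{lemma}\label{finite_lemma}
\begin{enumerate}[a)]
\item Constrained solutions with $\oC u=\lambda u$ are of finite type. More precisely, near each point of $\cU$ all their derivatives of some order $N$ are linear combinations of lower order ones. The coefficients are holomorphic, and locally continuous in $(M,a,b,\omega,\lambda)$ up to $M=0$.
\item If $u=\oG X$ is of finite type, then so is $X$.
\item Let $I\subseteq\R$ be the range of $y$ on $\S^3$. If a finite type solution is analytic near a sphere $\{x\}\times\S^3$, this remains true after continuation in $x\in\C\setminus(I\cup\{x_\pm\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a) we show that the joint principal symbol of the equations is injective at every complex covector $k\neq0$ in the span of $dx,d\vs$. By the Nullstellensatz, the prolonged symbol map is then surjective onto the derivatives of some order $N$. This is an open condition, and it gives the stated linear relations. Along any path these relations form a linear ODE for the jet of $u$.

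If $k^2\neq0$ the symbol of $P$ is injective. So let $k^2=0$, and replace $\nabla$ by $k$. Since $Q$ has the distinct eigenvalues $x,y$ on the span of $dx,d\vs$, we have $q:=k\cdot Qk\neq0$. The symbols of $\oD$ and $\oY$ force $u$ to be a tensor over the three dimensional space $U=\{k,hk\}^\perp$.

The symbol of $\oK$ is the derivation induced by the antisymmetric matrix $\pm\star(h\wedge k)$. This matrix annihilates $k$. It also annihilates $hk$, because $k^2=0$ and $k\wedge h\wedge h=0$. Half the trace of its square is $|h\wedge k|^2=q$. So it has eigenvectors $e_\pm$ with eigenvalues $\pm\sqrt q$, and $U$ is spanned by $k,e_+,e_-$.

For $s=0$ the symbol of $\oC$ is $q$. For $s=1$ it sends $k$ to $qk$, and $e_\pm$ to $qe_\pm$ modulo $k$. For $s=2$ the trace condition removes $e_+e_-$. The symbol of $\oZ$ sends $k\,k$ to $\frac43qk$, and $k\,e_\pm$ to $qe_\pm$ modulo $k$. Hence the symbol of $\oC$ acts as multiplication by $q$ on $e_\pm e_\pm$ modulo multiples of $k$, on $k\,e_\pm$ modulo $k\,k$, and on $k\,k$. In all cases it is injective.

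For b), the TT conditions on $u$ say that $X$ is a TT solution of $PX=0$. The second derivatives of $X$ are linear in $\nabla u$ and $X$, so $X$ continues along with $u$.

For c), analyticity at an axis means that certain combinations of the components, multiplied by fixed powers of $\vs^{1/2}$, are holomorphic at $\vs=0$, and similarly at $\vs=1$. Single-valuedness and the vanishing of the negative Laurent coefficients persist under continuation in $x$.
\end{proof}

The proof of b) also shows that an analytic field which is pure gauge on an open subset of the simply connected region $r>r_-$ is pure gauge throughout it.

\section{Growing Modes. Reduction of the Main Theorem to Real Frequencies}\label{red_sect}

The following facts are proved in the Appendix. When $(a,b)$ varies we identify the manifolds $\cM$ by diffeomorphisms which commute with the Killing fields and are trivial for large $r$.

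\begin{proposition}[Spectral theory of $P$]\label{spec_prop}
Fix $s$ and $m$.
\begin{enumerate}[a)]
\item The growing modes of frequency $\omega$ with $Pu=0$ form a finite dimensional space, and they decay exponentially in $r$. If this space is trivial for every $m$, then $P$ is bijective at frequency $\omega$. If it is not trivial, then there are non-zero growing modes with $Pu=0$ and the same $m$ for all nearby $(a,b)$.
\item Let $u_n\neq0$ be such modes, for parameters $(a_n,b_n)$ converging in the subextremal range. After normalizing and passing to a subsequence, $\omega_n\to\omega$ and $u_n\to u\neq0$ in $C^\infty_{loc}(\cM)$. If $\Im\omega>0$ then $u$ is a growing mode. If $\omega=0$ then $u=c\,r^{-2}+O(r^{-3})$ with $c$ a constant tensor. If $\omega\in\R\setminus0$ then, as $R\to\infty$,
\begin{equation}\label{sommerfeld}
R^{-1}\int_{R<r<2R}|u|^2\,d\bx=O(1),\qquad R^{-1}\int_{R<r<2R}\big|\nabla_{\bx}u-i\omega\,dr\otimes u\big|^2d\bx\to0 .
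\end{equation}
\end{enumerate}
\end{proposition}

We also use two known facts about the static case $a=b=0$; see \cite{IK,KI}, and also \cite{HKW}.
\begin{enumerate}[(T1)]
\item Growing modes with $\cE u=0$ are pure gauge.
\item A stationary solution of $\cE u=0$ with $m\neq0$, smooth on $\cM$ and decaying at infinity, is pure gauge up to a \emph{linearized rotation} when $s=2$. The latter is a variation of the angular momentum, and is built from a vector harmonic of degree $l=1$.
\end{enumerate}

From now on we fix subextremal $(a_*,b_*)$ with $a_*/b_*$ irrational, and consider the segment
\begin{equation}\label{ray}
(a,b)=\tau(a_*,b_*),\qquad 0\leqslant\tau\leqslant1 .
\end{equation}
For $\tau>0$ we then have $ab\neq0$ and $a^2\neq b^2$. The frequencies $\varpi_\pm=\omega-m\cdot\Omega_\pm$ along the horizon generators satisfy
\[
M(\varpi_+-\varpi_-)=(x_+-x_-)(m_1/a+m_2/b).
\]
So they vanish simultaneously only if $(\omega,m)=0$. The core of the paper is the following statement.

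\begin{theorem}[No mode reaches the real axis]\label{real_thm}
Fix $s$ and $m$. There is no sequence of non-zero constrained growing modes $u_n$, with parameters on the segment \eqref{ray}, such that $\oC u_n=\lambda_nu_n$ and $\Im\omega_n\to0$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{real_thm} implies Theorem \ref{main_thm_red}]
By Proposition \ref{spec_prop}a) it suffices to prove injectivity for each $m$, and only for a dense set of parameters. So we may work on the segment \eqref{ray}.

We argue by induction on $s$. If $u$ is a growing mode with $Pu=0$, then $\oD u$ and $\tr u$ are such modes of lower rank, so they vanish. By Lemma \ref{comm_lemma} the same then applies to $\oY u$. Thus every such mode is constrained. By Proposition \ref{C_prop} the operator $\oC$ acts on the finite dimensional space of these modes with given $(\omega,m)$. If that space is not trivial, it contains an eigenvector.

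Let $\mathcal A$ be the set of $\tau$ for which there are no such modes with the given $m$. It contains $0$ by (T1) and Lemma \ref{gauge_lemma}, and it is closed by Proposition \ref{spec_prop}a). Suppose $\tau_n\notin\mathcal A$ converge to $\tau\in\mathcal A$, and choose eigenvectors $u_n$. By Proposition \ref{spec_prop}b) their frequencies accumulate on the real axis, which contradicts Theorem \ref{real_thm}. So $\mathcal A$ is open, and $\mathcal A=[0,1]$.
\end{proof}

For the rest of the paper we assume that a sequence as in Theorem \ref{real_thm} exists. By complex conjugation we may take $\Re\omega_n\geqslant0$. Let $u\neq0$ be the limit from Proposition \ref{spec_prop}, with frequency $\omega\geqslant0$ and parameter $\tau$. Then $\lambda_n$ converges to some $\lambda$, and $u$ is a constrained solution with $\oC u=\lambda u$. So $u$ is of finite type. It is analytic on the large spheres by ellipticity. We will show that $u=0$.

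\section{Real Frequencies Part I: The Flux in the Complex Plane}\label{flux_sect}

Throughout this section $\omega$ is real. Let $u,u'$ be solutions of $\cE u=0$ with opposite $(\omega,m)$. Let $W(u,u')$ be the boundary term in Green's formula for $\cE$ on a sphere $x=\mathrm{const}$. It is locally independent of $x$. It is also gauge invariant, because a gauge field $X$ can be cut off in $x$.

On trace free fields $\cE-P$ takes values in gradients plus multiples of $g$, and these are orthogonal to TT fields. So for TT solutions we may normalize $W$ to be
\begin{equation}\label{W_def}
W(u,u')=\int_{\S^3}\big(u'\cdot\nabla^xu-u\cdot\nabla^xu'\big)(x-y)\,dV_{\S^3}.
\end{equation}
This expression is unchanged when $u$ and $u'$ are continued along the same path in $x$. At a real point $x$ put $u^*(x,\vs)=\overline{u(\bar x,\bar\vs)}$, and define the \emph{flux}
\[
\cJ(u,u')=\frac1{2i}W(u,u'^*),\qquad \cJ(u)=\cJ(u,u).
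\]
It is a Hermitian form. Complex conjugation reverses loops, so the monodromy around a real singular point adjacent to $x$ is self-adjoint for $\cJ$.

Continuation past a horizon in ingoing coordinates and in Boyer--Lindquist coordinates gives fields which differ by a non-zero constant factor. This does not affect the sign of $\cJ$. Near the horizons we use ingoing coordinates.

\subsection{The horizons}

We say $u$ is \emph{tame} at $x_\pm$ if, near the whole sphere, it is a finite sum of terms $(x-x_\pm)^\alpha\log^j(x-x_\pm)$ with holomorphic coefficients. In ingoing coordinates and for fixed $(\omega,m)$, the operator $(x-x_\pm)P$ has the form required by Lemma \ref{fuchs_lemma}, with $\zeta^2=x-x_\pm$. So finite type solutions which are analytic on the spheres are tame. In particular, one that is smooth on $\cM$ is holomorphic at $x_+$.

\begin{lemma}[Flux at a horizon]\label{horizon_lemma}
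Let $u$ be a solution of $\cE u=0$ which is tame at a horizon with surface gravity $\kappa$ and frequency $\varpi$. Let $\cJ_{right}$ be its flux to the right of the horizon. Let $\cJ_{left}$ be the flux of its continuation to the left through the upper half plane.
\begin{enumerate}[a)]
\item One has $\kappa(\cJ_{right}-\cJ_{left})\geqslant0$. Equality holds only if $u$ is gauge equivalent to a holomorphic solution.
\item Let $\varpi\neq0$, and let $u$ lie in a generalized eigenspace of the monodromy. Then $\varpi\cJ_{right}\leqslant0$ if the eigenvalue is $1$, and $\varpi\cJ_{right}\geqslant0$ otherwise. The flux vanishes only if $u$ is pure gauge. This is always the case if the eigenvalue is neither $1$ nor $e^{-2\pi\varpi/\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We give the proof for $s=2$. For $s=1$ it is the same with one index fewer, and for $s=0$ there is no gauge to fix.

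\step{1}{Null gauge}
Take Gaussian null coordinates $(z^0,z,z^A)$ as in \cite{HIW}. Here $\partial_0$ is the horizon generator, $\partial_z$ is null and geodesic, $z$ increases with $x$, and
\[
g^{z0}=1,\qquad g^{zz}=2\kappa z+O(z^2),\qquad g^{zA}=O(z).
\]
Integrating along $\partial_z$ we find a tame gauge transformation after which $u_{z\mu}=0$. Let $\hat u$ be the trace free part of $u_{AB}$, and let $u^\flat=(\tr u,u_{0A},u_{00})$.

The $zz$, $zA$ and $z0$ components of the linearized Ricci tensor, and the trace free part of its $AB$ components, give equations of the form
\begin{equation}\label{null_eqs}
\partial_z^2u^\flat=O(z)\partial_z^2u+L_1\partial_zu+L_2u,\qquad
\partial_z(2\kappa z\,\partial_z\hat u)-2i\varpi\,\partial_z\hat u=O(z^2)\partial_z^2\hat u+O(z)\partial_z^2u^\flat+zL_3\partial_z\hat u+L_4\partial_zu^\flat+L_5u .
\end{equation}
The $L_j$ are differential operators along the spheres with holomorphic coefficients. The second order terms are read off from the symbol of $\cE$. The left side of the second equation comes from $\Box\hat u$, since $\nabla_A\partial_0$ has no component along the spheres on the horizon.

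\step{2}{The leading singularity}
Write $u=u_{reg}+u_{sing}$, where $u_{reg}$ collects the terms $z^n$ with $n=0,1,2,\dots$ and no logarithm. Suppose $u_{sing}\neq0$. Let $c\,z^\alpha\log^jz$ be a leading term, with $\Re\alpha$ minimal and then $j$ maximal.

By the first equation in \eqref{null_eqs}, the singular part of $u^\flat$ starts at least one power of $z$ later. So $c$ is a trace free tensor on the sphere. The terms of order $z^{\alpha-1}$ in the second equation then leave only one possibility:
\begin{equation}\label{leading}
u_{sing}=c\,\ell(z)+O(|z|^{1-}),\qquad \ell(z)=z^{i\varpi/\kappa}\ \ \text{if }\varpi\neq0,\qquad \ell(z)=\log z\ \ \text{if }\varpi=0 .
\end{equation}
The remainder loses one power of $z$ with each $\partial_z$. In particular $c=0$ only if $u_{sing}=0$.

\step{3}{The flux}
Evaluate Green's form on the spheres $z=\mathrm{const}$. The part quadratic in $u_{reg}$ is continuous at $z=0$. The field $\cE u_{reg}=-\cE u_{sing}$ is holomorphic. So $W(u_{sing},u_{reg}^*)$ is holomorphic in the upper half disc with derivative $O(|\log z|)$, and it is continuous at $z=0$ as well.

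By \eqref{null_eqs} and \eqref{leading}, the part quadratic in $u_{sing}$ is a positive constant times
\[
\Im\big[\bar\ell\,(2\kappa z\partial_z-i\varpi)\ell\big]\,\|c\|_{L^2}^2+o(1).
\]
If $\varpi\neq0$, the first factor is $\varpi$ for $z>0$ and $\varpi e^{-2\pi\varpi/\kappa}$ for $z<0$. If $\varpi=0$, it is $0$ for $z>0$ and $-2\pi\kappa$ for $z<0$. In both cases the jump has the sign of $\kappa$ unless $c=0$. This proves a).

For b), suppose first that the eigenvalue is not $1$. The gauge transformation can be chosen in the same generalized eigenspace, so $u_{reg}=0$. The claims follow from \eqref{leading} and the last display. If the eigenvalue is $1$, apply the isometry $(t,\phi,\psi)\mapsto-(t,\phi,\psi)$. It preserves the flux, replaces $\varpi$ by $-\varpi$, and replaces the eigenvalue by $e^{2\pi\varpi/\kappa}\neq1$.
\end{proof}

\subsection{The curvature singularity}

As $\vs$ runs over the sphere, the singularity $x=y$ fills the interval $I\subseteq(-\infty,0)$.

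\begin{lemma}[Flux across the singularity]\label{ring_lemma}
Let $\tau>0$ and $(\omega,m)\neq0$. Let $u$ be of finite type and analytic on the spheres. If $u$ is continued from one side of $I$ to the other through the upper half plane, its flux does not change.
\end{lemma}

\begin{proof}
Let $\cN$ be the monodromy of $\cS$ around the line $x=y$.

\step{1}{$\cN$ is central}
We use the theorem of Oka and Sakamoto \cite{OS}. If two curves $C_1,C_2\subseteq\C^2$ of degrees $d_1,d_2$ meet in $d_1d_2$ distinct points, then
\[
\pi_1(\C^2\setminus(C_1\cup C_2))=\pi_1(\C^2\setminus C_1)\times\pi_1(\C^2\setminus C_2).
\]
The line $x=y$ meets the four lines $x=x_\pm$, $\vs=0,1$ in four distinct points. So a loop around it is central in $\pi_1(\cU)$. Thus $\cN$ does not depend on any choice of path, and it commutes with all other monodromies.

\step{2}{$\cN$ is unipotent}
Take linear coordinates on the orbits of the Killing fields such that
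\[
\partial_{t_0}=\partial_t,\qquad \partial_{t_1}=(a^2+b^2)\partial_t+a\partial_\phi+b\partial_\psi,\qquad \partial_{t_2}=ab\,(ab\,\partial_t+b\partial_\phi+a\partial_\psi).
\]
With $z=x-y$, $\cX=\Delta(x)/x$ and $\cY=\Delta_0(y)/y$, the metric \eqref{metric} becomes
\[
z\Big(\frac{dx^2}{4x\cX}-\frac{dy^2}{4y\cY}\Big)-\frac{\cX}{z}(dt_0-y\,dt_1)^2+\frac{\cY}{z}(dt_0-x\,dt_1)^2
-a^2b^2xy\Big(dt_2+\frac{dt_0-(x+y)dt_1}{xy}\Big)^2 .
\]
We work near a generic point of $z=0$, where $\cY-\cX=M$. Put $w=y+z\cY/(\cY-\cX)$. The two middle terms are then
\[
\frac{\cY-\cX}{z}(dt_0-w\,dt_1)^2-\frac{\cX\cY z}{\cY-\cX}\,dt_1^2,
\]
and $dz$, $dw$ are orthogonal to leading order. So, up to holomorphic units, an orthonormal coframe is
\[
e^0=z^{-\frac12}(dt_0-w\,dt_1),\qquad e^1=z^{\frac12}dz,\qquad e^2=z^{\frac12}(dw+O(z)),\qquad e^3=z^{\frac12}dt_1,
\]
together with a holomorphic form $e^4$. On $z=0$ the squares $c_j$ of the units satisfy $c_0c_1=c_2c_3=-1/(4y)$. The structure functions of the coframe are $O(z^{-3/2})$. Up to a common factor, their leading parts are those of the product of a line with the Gibbons--Hawking metric
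\[
g_0=z(dz^2+dw^2+dt_1^2)+z^{-1}(dt_0-w\,dt_1)^2 .
\]
It follows that in this frame $z^3P$ has the form required by Lemma \ref{fuchs_lemma}, with $\zeta^2=z$. Its indicial operator is that of the product. Since the frame of $g_0$ is parallel along $\partial_z$, this operator has the form $\alpha(\alpha-1)-B$ for a constant matrix $B$.

We determine the roots from explicit harmonic forms of $g_0$.
\begin{itemize}
\item On functions the roots are $0$ and $1$.
\item The one-forms $z^{-1/2}e^j$, $0\leqslant j\leqslant3$, are harmonic. So on one-forms the roots are $-\frac12$ and $\frac32$.
\item The two-forms $e^{02},e^{03},e^{12},e^{13}$, $e^{01}+e^{23}$ and $z^{-2}(e^{01}-e^{23})$ are closed and co-closed. So on two-forms the roots are $0,1,-2,3$.
\end{itemize}
The metric $g_0$ is hyperk\"ahler. Its trace free symmetric tensors form the bundle $\Lambda^+\otimes\Lambda^-$, in which one factor has a parallel basis that is constant in our frame. So the roots for these tensors are among those for two-forms. In every case $\alpha\in\mathbb Z+j/2$, where $j$ is the number of indices in $\{0,1,2,3\}$.

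Now take an eigenvector of $\cN$ with eigenvalue $e^{2\pi i\beta}$. By Lemma \ref{fuchs_lemma}, its frame components with $j$ such indices are $z^{\beta+j/2}$ times meromorphic functions. The leading term lies in the kernel of the indicial operator. Hence $\beta\in\mathbb Z$.

\step{3}{$\cN$ is invisible to the flux}
Let $S\subseteq\cS$ consist of the germs which are analytic on the sphere. By Lemma \ref{finite_lemma}c) it is preserved by continuation in $x$, and in particular by $\cN$. Choose a horizon with $\varpi\neq0$ and a real base point just to its right.

By Step 1, $\cN$ is self-adjoint for $\cJ$ and preserves each generalized eigenspace of the monodromy around that horizon. By Lemma \ref{horizon_lemma}b), $\cJ$ is semidefinite on each of these spaces. They are mutually orthogonal, because the monodromy is self-adjoint and every eigenvalue other than the two real ones belongs to pure gauge fields.

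A nilpotent operator which is self-adjoint for a semidefinite form takes values in the null space of the form. Therefore
\[
W\big((\cN-1)u',u''^*\big)=0\qquad\text{for all }u',u''\in S .
\]
This identity persists under continuation in $x$.

Let $u_L$ and $u_R$ be the values of $u$ to the left and to the right of $I$. The continuation of $u_L^*$ through the lower half plane is $u_R^*$. So its continuation through the upper half plane is $\cN^{\pm1}u_R^*$. Thus
\[
W(u_L,u_L^*)=W(u_R,\cN^{\pm1}u_R^*)=W(\cN^{\mp1}u_R,u_R^*)=W(u_R,u_R^*).\qedhere
\]
\end{proof}

\subsection{The two infinities}

\begin{lemma}\label{infinity_lemma}
Let $u$ be either the limit from Section \ref{red_sect} with $\omega>0$, or any stationary finite type solution on $\cM$ which is $O(r^{-2})$. Then $\cJ(u)\geqslant0$ for $x>x_+$, and the continuation of $u$ through the upper half plane has zero flux to the left of $I$.
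\end{lemma}

\begin{proof}
If $\omega=0$, the flux for $x>x_+$ vanishes by the decay of $u$. If $\omega>0$, average \eqref{W_def} over $R<r<2R$ and use \eqref{sommerfeld}. This shows that the flux is a positive multiple of
\[
\lim_{R\to\infty}\omega R^{-1}\int_{R<r<2R}\bar u\cdot u\,d\bx .
\]
By \eqref{sommerfeld} and $\oD u=0$, the contraction of $u$ with the null vector $\partial_t+\partial_r$ tends to zero in the same averaged sense. The Lorentzian square of a tensor whose contraction with a null vector vanishes is non-negative. So $\cJ(u)\geqslant0$.

The second claim follows from the usual complex scaling argument. On the ray $r=\rho e^{i\alpha}$, $0\leqslant\alpha\leqslant\pi/2$, and for large $\rho$, the equation $Pu=0$ is an elliptic $O(\rho^{-2})$ perturbation of $(\Delta_{\R^4}+\omega^2e^{2i\alpha})u=0$. We apply interior analytic estimates on balls of radius comparable to $\rho$. They transfer a bound on one ray to the rays within a small fixed angle $\delta$, at the cost of a factor $Ce^{C\delta|\omega|\rho}$.

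If $\omega=0$, this gives $u=O(\rho^{-2})$ on every ray. If $\omega>0$, we apply it to $u_n$. We have $\Im(\omega_ne^{i\alpha})>0$. So an $L^2$ solution on the ray decays exponentially, with a bound in terms of its values on a compact set that is locally uniform in $\alpha$. The set of $\alpha$ for which $u_n\in L^2$ is therefore open and closed, and it contains $\pi/2$. For $\alpha=\pi/2$ the bound is uniform in $n$, since $\Re\omega_n\to\omega>0$. By Lemma \ref{finite_lemma} the $u_n$ converge on compact parts of this ray. So $u$ decays exponentially on it.

The ray $\alpha=\pi/2$ is the negative $x$ axis. In both cases \eqref{W_def} tends to zero along it.
\end{proof}

\subsection{Proof of Theorem \ref{real_thm} for $\omega\neq0$}

\begin{proposition}\label{contour_prop}
Let $u$ be as in Lemma \ref{infinity_lemma}. If $\tau>0$ and $(\omega,m)\neq0$, or if $\tau=0$ and $\omega>0$, then $u$ is pure gauge.
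\end{proposition}

\begin{proof}
The field $u$ is holomorphic at $x_+$, so its flux has one value $\cJ\geqslant0$ on all of $x>x_-$. If $\tau=0$ then $\varpi_+=\omega>0$. Lemma \ref{horizon_lemma}b) then shows that $\cJ=0$ and that $u$ is pure gauge.

Let $\tau>0$, and continue $u$ through the upper half plane. Its flux vanishes to the left of $I$ by Lemma \ref{infinity_lemma}. It therefore vanishes between $I$ and $x_-$ by Lemma \ref{ring_lemma}. Since $\kappa_-<0$, Lemma \ref{horizon_lemma}a) gives $\cJ\leqslant0$. Hence $\cJ=0$, and $u$ is gauge equivalent near $x_-$ to a holomorphic solution.

At least one of $\varpi_\pm$ is non-zero. At the corresponding horizon Lemma \ref{horizon_lemma}b) shows that $u$ is pure gauge. By analyticity it is pure gauge everywhere.
\end{proof}

If $\omega>0$, Proposition \ref{contour_prop} and Lemma \ref{gauge_lemma} give $u=0$. This is the desired contradiction.

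\section{Real Frequencies Part II: Stationary Limits}\label{zero_sect}

It remains to treat $\omega=0$. Here Lemma \ref{gauge_lemma} is not available, and Proposition \ref{contour_prop} does not cover $m=0$. We first classify the stationary solutions. We then use the eigenvalue $\lambda$ to show that none of them is a limit of growing modes.

\subsection{Stationary solutions}

\begin{lemma}[Axisymmetric solutions]\label{carter_lemma}
Let $u$ be a smooth solution of $\cE u=0$ on $\cM$ with $(\omega,m)=0$. Suppose that $u=O(r^{-2})$ if $s=0$, and $u=O(r^{-3})$ if $s=1,2$. If $s=2$, suppose also that the linearized Komar angular momenta of $u$ vanish. Then $u$ is pure gauge in $r>r_+$.
\end{lemma}

\begin{proof}
For $s=0$, multiply by $\bar u$ and integrate over $r>r_+$. For $s=2$ we consider the metric $g+\epsilon u$ with its $n=2$ rotational Killing fields $\xi_i$. For $s=1$ we consider the metric $g+(d\vartheta+\epsilon u)^2$ on $\cM\times\S^1$, with $n=3$. We may take $u$ real. Both metrics are Ricci flat to first order in $\epsilon$. We write $\delta$ for $\frac d{d\epsilon}|_{\epsilon=0}$.

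\step{1}{The harmonic map}
We recall the standard reduction of such vacuum metrics, see \cite{HY}.
\begin{itemize}
\item The orbits of $\xi,\xi_1,\dots,\xi_n$ are orthogonal to a family of surfaces.
\item Let $-\varrho^2$ be the Gram determinant of these fields. Then $\varrho$ is harmonic on the orbit space, with a conjugate $z$ that is smooth up to the axes and the horizon.
\item The matrix $F_{ij}=g(\xi_i,\xi_j)$ and the twist potentials $\chi_i$ define an axisymmetric harmonic map $\Phi(\varrho,z)$ from $\R^3\setminus\{\varrho=0\}$ to $SL(n+1,\R)/SO(n+1)$.
\item The remaining coefficients of the metric are found from $\Phi$ by quadrature.
\end{itemize}
The target has non-positive curvature, and its metric is comparable to $\tr(F^{-1}dF)^2+(\det F)^{-1}F^{ij}d\chi_id\chi_j$. These facts follow from pointwise identities, so they hold to first order in $\epsilon$. At $\epsilon=0$:
\[
\varrho^2=\Delta(x)\,\vs(1-\vs),\qquad z=\tfrac14(2x-x_+-x_-)(1-2\vs).
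\]

\step{2}{Normalizations}
By a radial gauge transformation supported near $r_+$ we arrange $\delta(\varrho^2)=0$ on the horizon. Then $\delta\varrho/\varrho$ is smooth.

The difference of the values of $z$ at the two poles of the horizon is $\frac12(x_+-x_-)$, and
\[
(x_+-x_-)^2=(M-(a+b)^2)(M-(a-b)^2).
\]
This has positive derivative in $M$ when the angular momenta, which are proportional to $Ma$ and $Mb$, are held fixed. So for $s=2$ we can subtract from $u$ a variation $\dot g$ of the Myers--Perry parameters, with fixed angular momenta, such that $\delta z=0$ at both poles. For $s=1$ we have $\delta\varrho=\delta z=0$ from the start.

Each $\chi_i$ is constant on each of the two axes. The difference of the two constants is an angular momentum, or the electric charge when $i=3$. These have zero variation, so we can take $\delta\chi_i=0$ on both axes.

\step{3}{Maximum principle}
Let $X$ be the vector field on the orbit space with $X\varrho=\delta\varrho$ and $Xz=\delta z$. Since $\delta z$ vanishes at the poles, the functions $X^x/(x-x_+)$ and $X^\vs/(\vs(1-\vs))$ are bounded. They tend to zero at infinity.

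The variation of $\Phi$ at fixed $(\varrho,z)$ is the Jacobi field $\delta\Phi-d\Phi(X)$. It is bounded. Indeed $d\Phi(X)$ is bounded by what was just said, and $F^{-1}\delta F$ is bounded by the smoothness of $u$. Also $\delta\chi_i$ vanishes to second order at each axis, and to fourth order where $\xi_i=0$. The Jacobi field tends to zero at infinity, because $u-\dot g=O(r^{-2})$ and $\delta\chi_i=O(1)$.

Its squared norm is subharmonic off the line $\varrho=0$, and this line is removable for bounded subharmonic functions. So the Jacobi field vanishes. The constants of integration in the quadratures vanish by the decay at infinity. Hence $u-\dot g$ is pure gauge off the axes, and the gauge field extends across them as in Lemma \ref{finite_lemma}b).

Finally, the linearized mass is gauge invariant, and it vanishes for $u=O(r^{-3})$. So $\dot g$ does not change $M$. Since it does not change the angular momenta either, $\dot g=0$.
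\end{proof}

\begin{proposition}\label{stat_prop}
Let $u$ be a stationary finite type solution on $\cM$, with the decay stated in Lemma \ref{carter_lemma}. If $s=2$ and $m=0$, assume that its linearized angular momenta vanish. If $s\leqslant1$, then $u=0$. If $s=2$, then $u$ is pure gauge, up to a linearized rotation when $\tau=0$.
\end{proposition}

\begin{proof}
Use Lemma \ref{carter_lemma} if $m=0$, Proposition \ref{contour_prop} if $m\neq0$ and $\tau>0$, and (T2) if $m\neq0$ and $\tau=0$. This proves the cases $s=0$ and $s=2$. For $s=1$ it gives $u=\oG\varphi$. After subtracting a constant, $\varphi$ is $O(r^{-2})$, and it is of finite type by Lemma \ref{finite_lemma}b). So $\varphi=0$.
\end{proof}

\subsection{A lower bound for the eigenvalue}

The next lemma expresses the fact that gravitational radiation starts with the quadrupole.

\begin{lemma}\label{lambda_lemma}
If $s=2$ and $\omega_n\to0$, then $\lambda\geqslant5$.
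\end{lemma}

\begin{proof}
\step{1}{Passage to flat space}
Multiply all lengths by $|\omega_n|$. This leaves $\oC$ unchanged, makes the frequencies unimodular, and sends $(M,a,b)$ to zero. Normalize the jet of $u_n$ of order $N$ at a point with $r=1$ off the axes.

By Lemma \ref{finite_lemma}a), a subsequence converges near $r=1$ away from the axes. By Cauchy's formula in $\vs$ it converges at the axes as well. The limit, which we call $u$ in this proof only, is a non-zero constrained solution on an annulus in Minkowski space. It has non-zero frequency and satisfies $\oC u=\lambda u$.

Here $h=\bx\wedge\xi$, and all our operators commute with $SO(4)$. So we may assume that $u$ belongs to a single representation. It is then of scalar, vector or tensor type, with some degree $l$. The operator $\oK$ is a multiple of the difference of the two Casimir operators of $SO(4)$, and on tangential one-forms it is the curl of the unit sphere. Thus $\oK^2$ equals $0$, $(l+1)^2$, $4(l+1)^2$ on the three types.

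\step{2}{Radiation gauge}
Since $\oE$ is now invertible, any $\gamma$ is gauge equivalent to a unique purely spatial tensor:
\[
\gamma^{rad}_{ij}=\gamma_{ij}-2\oE^{-1}\partial_{(i}\gamma_{j)0}+\oE^{-2}\partial_i\partial_j\gamma_{00}.
\]
In this proof $\partial_i=\partial/\partial\bx^i$. By the Einstein equations $u^{rad}$ is a TT solution of the wave equation. It is non-zero by Lemma \ref{gauge_lemma}. Put
\[
p_j=\bx^iu^{rad}_{ij},\qquad \varphi=\bx^jp_j .
\]
These solve the wave equation too. With $D=r\partial_r$, this says that $r^2\oE^2-D^2-2D$ acts on them as $\Delta_{\S^3}$.

For scalar type $\varphi\neq0$. For vector type $\varphi=0$ and $p\neq0$. For tensor type $p=0$. Moreover $l\geqslant2$. Otherwise there is no trace free tensor harmonic, and the divergence condition becomes an Euler equation for $\varphi$ or $p$. That is incompatible with the wave equation at non-zero frequency.

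\step{3}{The eigenvalue}
We have $\oY u^{rad}=-2\oE p$ and $\oY p=-\oE\varphi$. So $\oY u=0$ and \eqref{comm2} give
\[
u=u^{rad}+\tfrac12\oG p+\tfrac1{12}\oG\oG\varphi .
\]
Put $w=\frac14p+\frac1{12}d_{\bx}\varphi$, so that $\bx\cdot w=\frac1{12}(D+3)\varphi$. Then $\gamma=\oH u$ has the components
\[
\gamma_{00}=2\oE(\bx\cdot w),\qquad \gamma_{0j}=\tfrac1{12}\bx_j\oE^2\varphi+(D+3)w_j,\qquad \gamma_{ij}=2\oE\,\bx_{(i}w_{j)} .
\]
Substituting these in the formula for $\gamma^{rad}$ we find
\begin{align*}
\oE\,\bx^i\bx^j\gamma^{rad}_{ij}&=\tfrac13\big(r^2\oE^2-(D-1)(D+3)\big)\varphi=\tfrac13\big(3-l(l+2)\big)\varphi &&\text{(scalar type)},\\
\oE\,\bx^i\gamma^{rad}_{ij}&=\tfrac14\big(r^2\oE^2-(D-1)(D+3)\big)p_j=\tfrac14\big(3-l(l+2)\big)p_j &&\text{(vector type)},
\end{align*}
while $\gamma=0$ for tensor type. Modulo gauge $\oC=\frac14\oK^2-3\oE\oH$. So $\lambda$ equals $l(l+2)-3$, $(l+1)^2-3$ or $(l+1)^2$ in the three cases. Each of these is at least $5$.
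\end{proof}

\subsection{Proof of Theorem \ref{real_thm} for $\omega=0$}

\step{1}{The limit has no charges}
We have $u=c\,r^{-2}+O(r^{-3})$. If $s\geqslant1$, the divergence condition shows that every component of $c$ with a spatial index vanishes. If $s=2$, the trace condition then gives $c=0$. If $s=1$, the remaining component is a multiple of the electric charge.

The charge is the period of a closed three-form. So are the linearized Komar angular momenta when $s=2$ and $m=0$. These periods are independent of time, so they vanish for $u_n$, and hence for $u$. Thus Proposition \ref{stat_prop} applies. If $s\leqslant1$ it gives $u=0$, and we are done.

\step{2}{Linearized rotations}
Let $s=2$. Since $\oE u=0$, the eigenvalue equation reads
\begin{equation}\label{eigen0}
\lambda u=\tfrac14\oK^2u+\tfrac34\oG\oZ u .
\end{equation}
If $\tau=0$, the operator $\oK$ involves only the connection of the round sphere, so $\oK^2=4$ on linearized rotations. Since $\lambda\neq1$ by Lemma \ref{lambda_lemma}, equation \eqref{eigen0} modulo gauge shows that $u$ contains no linearized rotation. So in all cases $u=\oG X$ with $X$ stationary.

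By \eqref{eigen0} and Lemma \ref{K_lemma}, the vector field
\begin{equation}\label{killing}
\lambda X-\tfrac14\oK^2X-\tfrac34\oZ u
\end{equation}
is a Killing field of $g$. Note that $\oZ u=O(r^{-2})$.

\step{3}{Asymptotic symmetries}
Since $\oG X=O(r^{-3})$, integration along rays shows that $X=X_0+o(r)$ for a Euclidean rotation $X_0$. Then \eqref{killing} is $(\lambda-1)X_0+o(r)$. As $\lambda\neq1$, some Killing field of $g$ is asymptotic to $X_0$, and we subtract it from $X$.

Now $X=X_1+o(1)$ for a translation $X_1$, and \eqref{killing} is $\lambda X_1+o(1)$. As $\lambda\neq0$, we can remove $X_1$ in the same way.

Then $X$ is a decaying divergence free solution of $PX=0$. So $X=c\,r^{-2}\xi+O(r^{-3})$, and the Killing field \eqref{killing} is zero. In Minkowski space the field $\gamma=\oG(r^{-2}\xi)=2v^0(\bx\cdot v)r^{-4}$ satisfies
\[
\oD\oH^2\gamma=16\,v^0r^{-2},\qquad \oi\oH\gamma=4\,v^0r^{-2},\qquad \oH\oi\gamma=2\,v^0r^{-2},\qquad Q\cdot\gamma=0 .
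\]
As $\xi\cdot v=-v^0$, this gives $\oZ\gamma=-4r^{-2}\xi$. The leading term of \eqref{killing} is therefore $(\lambda+3)c\,r^{-2}\xi$, and $c=0$.

So $X=O(r^{-3})$, and $X$ is of finite type by Lemma \ref{finite_lemma}b). Proposition \ref{stat_prop} with $s=1$ gives $X=0$. Hence $u=0$. This completes the proof of Theorem \ref{real_thm}, and with it that of Theorem \ref{main_thm}. \qed

\section{Appendix: Fuchsian Equations, Null Geodesics, and Spectral Theory}

\begin{lemma}[Moderate growth]\label{fuchs_lemma}
Let $L$ be a polynomial of degree two in $\zeta\partial_\zeta$ and $\zeta\partial_w$, where $\zeta\in\C$ and $w\in\C^d$. Suppose its coefficients are matrices holomorphic near the origin, and that the coefficient of $(\zeta\partial_\zeta)^2$ is invertible. Let $u$ be a multivalued holomorphic solution of $Lu=0$ on $\zeta\neq0$ whose branches span a finite dimensional space. Then near the origin $u$ is a finite sum of terms $\zeta^\alpha\log^j\zeta$ with holomorphic coefficients.
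\end{lemma}

\begin{proof}
The vector $U=(u,\zeta\partial_\zeta u,\zeta\partial_wu)$ solves a system $\partial_\zeta U=\zeta^{-1}AU+B\cdot\partial_wU$ with $A,B$ holomorphic. On a ray in the $\zeta$ plane we can add a multiple of the equation $\partial_{\bar w}U=0$ to make this system symmetric hyperbolic. The energy estimate on complex balls in $w$, shrinking at bounded speed as $|\zeta|$ decreases, gives $|U|\lesssim|\zeta|^{-C}$. Now put the monodromy in Jordan form and apply Riemann's removable singularity theorem.
\end{proof}

\begin{lemma}[Null geodesics]\label{geo_lemma}
Followed to the past, every null geodesic in $\cM$ escapes to infinity, tends to the conormal bundle of the event horizon, or tends to a trapped set $\Gamma$. Those with zero energy are of the second kind.

The set $\Gamma$ lies in $r>r_+$. At fixed energy it is compact and normally hyperbolic, with smooth stable and unstable manifolds of codimension one whose intersection is symplectic.

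For each $\delta>0$ there is a smooth Hermitian metric on tensors over $\Gamma$ whose logarithmic derivative under parallel transport along the flow is at most $\delta$.
\end{lemma}

\begin{proof}
For a covector $k=-\omega\,dt+m_1d\phi+m_2d\psi+k_xdx+k_\theta d\theta$ one has
\[
(x-y)k^2=4\Delta k_x^2-\frac{C(x)}{\Delta}+\Lambda,\qquad
\Lambda=k_\theta^2+\Big(\frac{m_1}{\sin\theta}-a\omega\sin\theta\Big)^2+\Big(\frac{m_2}{\cos\theta}-b\omega\cos\theta\Big)^2 .
\]
Here
\[
C=\frac{N^2-(bm_1+am_2-ab\omega)^2\Delta}{x},\qquad N=\omega\Delta_0-am_1(x+b^2)-bm_2(x+a^2).
\]
The function $C$ is a polynomial with leading term $\omega^2x^3$. It is affine if $\omega=0$, and it satisfies $C(x_\pm)\geqslant0$. Along null geodesics $\Lambda$ is constant, and $\dot x^2=16\,\mathcal R(x)$ with $\mathcal R=C-\Lambda\Delta$.

Since $\mathcal R(x_+)\geqslant0$, the polynomial $\mathcal R$ has at most two roots in $x>x_+$, counted with multiplicity. If $\omega=0$ and $\Lambda>0$ it is concave and has at most one.

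A double root at $x_+$ forces $N(x_+)=0$ and $\Lambda=0$. But $\Lambda=0$ gives $N=\omega x(x-y)$, so then $k$ is a multiple of $dx$. Thus a geodesic which approaches $x_+$ without crossing it tends to the conormal bundle.

The trapped geodesics correspond to double roots $x_0>x_+$. For these $\omega\neq0$, and $x_0$ is a non-degenerate minimum of $C/\Delta$, with some value $\Lambda_0(\omega,m)$. Such roots stay away from $x_+$ by the previous paragraph, and away from infinity by asymptotic flatness. This proves the trichotomy and the compactness of $\Gamma$.

Near $\Gamma$ put
\[
\varphi_\pm=2\sqrt\Delta\,k_x\mp\operatorname{sgn}(x-x_0)\sqrt{C/\Delta-\Lambda_0}.
\]
Then $(x-y)k^2=\varphi_+\varphi_-+\Lambda-\Lambda_0$, the function $\Lambda-\Lambda_0$ Poisson commutes with $\varphi_\pm$, and $\{\varphi_+,\varphi_-\}\neq0$. This is the required normal hyperbolicity.

For the last claim, choose on $\Gamma$ a smooth stationary null covector $\bar k$ with $k\cdot\bar k=-1$. Decompose a parallel vector as $X_1k+X_2+X_3\bar k$, with $X_2$ orthogonal to $k$ and $\bar k$. Then $\dot X_3=0$, the projected derivative of $X_2$ is $O(|X_3|)$, and $\dot X_1=O(|X_2|)$. So the norm $\delta^2|X_1|^2+|X_2|^2+\delta^{-2}|X_3|^2$ has logarithmic derivative $O(\delta)$, and so do its tensor powers.
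\end{proof}

\begin{proof}[Proof of Proposition \ref{spec_prop}]
Write $P(\omega)$ for the operator induced on $\Sigma$. We use two standard consequences of the dynamics in Lemma \ref{geo_lemma}. They hold for any wave operator with scalar principal symbol on a tensor bundle, locally uniformly in the parameters. Their derivation for Kerr in \cite[\S4]{HHV} uses the same ingredients.
\begin{enumerate}[i)]
\item (Bounded frequencies; \cite[\S2]{Va}, \cite[Appendix E]{DZ}) The hypotheses are that the horizon is non-degenerate, that $r=r_0$ is space-like, and that no geodesic of zero energy is trapped. Then for bounded $\omega$ with $\Im\omega\geqslant0$, and for $j$ and $R$ large,
\[
\|u\|_{H^j(r\leqslant R)}\lesssim\|P(\omega)u\|_{H^{j-1}(r\leqslant2R)}+\|u\|_{L^2(r\leqslant2R)},
\]
and a dual estimate holds for the adjoint.
\item (High frequencies) For each $\Gamma_0>0$, the operator $P(\omega)$ is injective on $H^\infty$ when $0<\Im\omega\leqslant\Gamma_0$ and $|\omega|$ is large. This combines the semiclassical version of i), the radial estimate at infinity \cite{VZ,Va2}, and the $O(h^{-2})$ resolvent bound at a normally hyperbolic trapped set \cite[Theorem 1]{Dy}, where $h=|\omega|^{-1}$. On bundles the last bound requires the skew-adjoint part of the subprincipal operator to be less than half the normal expansion rate, for some inner product on phase space \cite{Hi}. For $P$ the subprincipal operator is parallel transport, so this follows from the last claim of Lemma \ref{geo_lemma}.
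\end{enumerate}

For $\Im\omega>0$ the operator $P(\omega)$ is also elliptic at infinity. With i), it is then an analytic Fredholm family from $\{u\in H^j:P(\omega)u\in H^{j-1}\}$ to $H^{j-1}$. Its kernel is smooth and exponentially decaying. By the energy estimate it is invertible for large $\Im\omega$, so it has index zero. The poles of the inverse persist under small perturbations \cite[\S2.7]{Va}. This proves a).

For b), the frequencies $\omega_n$ are bounded by ii) and the energy estimate. Let $\|\cdot\|_{LE}$ and $\|\cdot\|_{LE^*}$ be the dyadic local energy norms of \cite{ST} at fixed time, with weights $r^{-1/2}$ and $r^{1/2}$. The flat resolvent $R_0(\omega)$ on $\R^4$ satisfies
\[
\|(\nabla U,\omega U,\langle r\rangle^{-1}U)\|_{LE}\lesssim\|(\Delta_{\R^4}+\omega^2)U\|_{LE^*}
\]
uniformly in $\Im\omega>0$, see \cite{MST}. Apply this to $U_n=\chi u_n$, where $\chi$ cuts off to $r>R$. The coefficients of $P(\omega)-\Delta_{\R^4}-\omega^2$ are $O(r^{-2})$, $O(r^{-3})$ and $O(r^{-4})$ on the terms of order two, one and zero in $(\nabla,\omega)$. So for large $R$ these terms can be absorbed, using elliptic regularity for the second derivatives.

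Together with i), this bounds $u_n$ in $C^\infty_{loc}$ and in the local energy norm in terms of $\|u_n\|_{L^2(r\leqslant4R)}$. We normalize the latter to be $1$. A subsequence then converges to some $u\neq0$, and $\chi u=R_0(\omega+i0)F$ with $\langle r\rangle F\in L^2$. If $\Im\omega>0$, this shows that $u$ is a growing mode. If $\omega\in\R\setminus0$, it gives \eqref{sommerfeld} by \cite{AH}. If $\omega=0$, the expansion follows from the Newtonian potential and scaled elliptic estimates.
\end{proof}

\end{document}
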